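\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{stp}[thm]{Setup}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\tw}{\mathsf T}
\newcommand{\homb}{\hom^{\bullet}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Br}{Br}
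\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ind}{ind}

\title{Algebraic and transcendental entropy on K3 categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an autoequivalence of the derived category of a projective K3 surface whose categorical entropy is the logarithm of a transcendental number. This gives a negative answer to the algebraicity question of Dimitrov, Haiden, Katzarkov and Kontsevich, in the smallest possible dimension. The autoequivalence is the composite of one spherical twist and a Fourier--Mukai transform on a Kummer surface. We also show that the K3 category of a Dynkin graph behaves in the opposite way: there the entropy of every braid is the logarithm of an algebraic unit, as in Thurston's theory for surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

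Let $\Phi$ be an autoequivalence of a triangulated category with split generator $G$. Its \emph{categorical entropy} $h(\Phi)$, introduced in \cite{DHKK}, is the exponential growth rate of the number of cones needed to build $\Phi^nG$ from $G$. We call
\[
\lambda(\Phi):=e^{h(\Phi)}
\]
the \emph{stretch factor} of $\Phi$. The model is the stretch factor of a pseudo-Anosov map. By Thurston's theory \cite{Thu}, that number is an eigenvalue of an integer matrix, because mapping classes act piecewise linearly on a finite-dimensional space. Dimitrov, Haiden, Katzarkov and Kontsevich ask in \cite[\S 4]{DHKK} whether algebraicity persists for smooth and proper categories.

K3 categories are a natural test. Lewis \cite{Lew} describes the action of mutation functors on the K3 category of an affine or hyperbolic graph through real variations of stability, in the sense of \cite{ABM}. The input is a linear central charge together with a choice of side at each wall, and this choice fixes a homological shift. One would like to know whether data of this kind, a lattice of finite rank and some choices of side, control the long-term behaviour of every autoequivalence of a K3 category. In this paper we show that they do for Dynkin graphs, and that no integer matrix can do so for K3 surfaces.

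\subsection{Main results}

Say that a principally polarised complex abelian surface has \emph{real multiplication} if it has a Rosati-symmetric endomorphism generating a real quadratic field. The square of any elliptic curve is an example.

\begin{thm}[\ref{thm:main}]\label{thm:A}
Let $X$ be the Kummer surface of a principally polarised abelian surface with real multiplication. Then $\Db(X)$ has an autoequivalence $\Psi$ whose stretch factor is transcendental.
\end{thm}

The functor is $\Psi=\tw_S\circ\Phi$. Here $\Phi$ is the Fourier transform of the abelian surface followed by a line bundle twist, and $\tw_S$ is the spherical twist at the origin. Equivariant sheaves supported at the origin form the standard heart of the graph $\widetilde A_1$, and $S$ is a vertex simple. So $\Psi$ combines one of the mutations studied in \cite{Lew} with one global symmetry. We compute $\lambda=\lambda(\Psi)$ exactly, as the solution of
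\begin{equation}\label{eq:intro}
\sum_{j\geq1}\bigl|\chi(S,\Phi^jS)\bigr|\,\lambda^{-j}=1 .
\end{equation}
The Euler characteristics satisfy a linear recurrence, but their signs follow an irrational rotation. This forces transcendence.

On curves, stretch factors are spectral radii on the numerical Grothendieck group \cite{Kik}, so dimension two is minimal. Higher dimensions follow formally.

\begin{cor}[\ref{cor:higher}]
Transcendental stretch factors occur on smooth projective varieties of every dimension at least two, and on projective hyperk\"ahler manifolds of every positive even dimension.
\end{cor}

Our second result is positive. It extends Thurston's algebraicity theorem to all simply laced braid groups of finite type.

\begin{thm}[\ref{thm:dynkin}]\label{thm:B}
Let $\Gamma$ be an ADE graph with $N$ positive roots. The stretch factor of any braid acting on the K3 category of $\Gamma$ is an eigenvalue of a matrix in $\mathrm{GL}_N(\Z)$. In particular, it is an algebraic unit of degree at most $N$.
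\end{thm}

We do not settle the corresponding question for affine and hyperbolic graphs; see Remark~\ref{rmk:open}.

The closest earlier work is as follows. Fan \cite{Fan} and Ouchi \cite{Ouc} composed a spherical twist with a line bundle twist to show that entropy can exceed the value predicted by the action on cohomology. Fan obtained an equation of the shape \eqref{eq:intro}. There the signs are constant, so the solution is algebraic. Proposition~\ref{ppn:renewal} is a general form of his computation. Entropy on abelian surfaces was studied in \cite{Yos}. The idea that an irrational rotation inside such an equation produces transcendence is due to Bell, Diller and Jonsson \cite{BDJ}, who applied it to degrees of rational maps; see also \cite{BDJK}. Our Diophantine argument is of the same kind as theirs and as those in \cite{CZ,LOW}, and we give it in full. To our knowledge, no transcendental stretch factor was previously known for an autoequivalence of a smooth projective variety.

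In type $A$, algebraicity can be read off from curves in a punctured disc, using \cite{KS,Th2}. Rank two was treated by finite automata in \cite{BDL,Hen}. The piecewise linear maps in our proof of Theorem~\ref{thm:B} are Lusztig's \cite{Lus}, and their interpretation through Harder--Narasimhan filtrations is that of \cite{BKT}. What we add is an inequality which forces the limit of an orbit to remain on one side of every wall.

\subsection{Structure of the paper}

In \S\ref{sec:back} we collect what is needed on entropy, graph categories, abelian surfaces and sums of units. In \S\ref{sec:dynkin} we prove Theorem~\ref{thm:B}. In \S\ref{sec:trans}, which is independent of \S\ref{sec:dynkin}, we derive \eqref{eq:intro} and prove Theorem~\ref{thm:A}.

\subsection{Notation and conventions}

The base field is $\C$, and functors are derived. A \emph{K3 category} is an Ext-finite $2$-Calabi--Yau triangulated category. We put $\Hom^\bullet(E,F)=\bigoplus_k\Hom(E,F[k])$ and write $\homb(E,F)$ for its total dimension. Similarly $\ext^1(E,F)=\dim\Hom(E,F[1])$. An object $E$ is \emph{rigid} if $\ext^1(E,E)=0$. For a real number $y$, we write $\|y\|$ for its distance to $\Z$.

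\section{Background}\label{sec:back}

\subsection{Entropy}

Let $G$ be a split generator of a triangulated category. For an object $E$, let $\delta(G,E)$ be the least $m$ such that $E$ is a summand of an iterated extension of $m$ shifts of $G$. Then
\[
\lambda(\Phi)=\lim_{n\to\infty}\delta(G,\Phi^nG)^{1/n}
\]
exists and does not depend on $G$ \cite[\S 2]{DHKK}. For the derived category of a smooth projective variety, \cite[Theorem 2.6]{DHKK} gives
\begin{equation}\label{eq:entropy}
\lambda(\Phi)=\lim_{n\to\infty}\homb(G,\Phi^nG)^{1/n}.
\end{equation}
Since $G$ is a split generator, $\homb(E,\Phi^nF)=O(\homb(G,\Phi^nG))$ for all fixed $E$ and $F$.

An object $S$ of a K3 category is \emph{spherical} if $\Hom^\bullet(S,S)=\C\oplus\C[-2]$. Its twist $\tw_S$ is an autoequivalence \cite{ST} fitting into triangles
\begin{equation}\label{eq:twist}
\Hom^\bullet(S,E)\otimes S\longrightarrow E\longrightarrow \tw_SE .
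\end{equation}
For any autoequivalence $\Phi$ we have $\Phi\tw_S\cong\tw_{\Phi S}\Phi$.

\subsection{Graph categories}\label{ssec:graph}

Let $\Gamma$ be an ADE graph. Consider the derived category of nilpotent modules over the preprojective algebra of its affine extension, and let $\D_\Gamma$ be the thick subcategory generated by the vertex simples $S_i$ with $i\in\Gamma$. This is a K3 category with a standard heart of finite length, whose simples are the spherical objects $S_i$. Its Grothendieck group with the Euler form $\chi$ is the root lattice, which is even and positive definite. The twists $\tw_{S_i}$ define an action of the braid group $\Br_\Gamma$.

Let $\Stab^\circ$ be the component of the space of stability conditions \cite{Bri07} containing those with the standard heart. By \cite[Theorem 1.1]{Bri09}, the braid group preserves $\Stab^\circ$, and $\sigma=(Z,\cP)\mapsto Z$ is a local homeomorphism onto the set of charges that vanish on no root.

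The first two parts of the next lemma go back to \cite{IU}, and the third to Mukai.

\begin{lem}\label{lem:mukai}
Fix the heart of a bounded t-structure on $\D_\Gamma$, and let $H(E)=\bigoplus_kH^k(E)$ be the sum of the cohomology objects of $E$.
\begin{enumerate}
\item We have $\ext^1(H(E),H(F))\leq\homb(E,F)$.
\item If $E$ is spherical, then $H(E)$ is rigid.
\item If $M\subseteq H$ in the heart and $\Hom(M,H/M)=0$, then $\ext^1(M,M)\leq\ext^1(H,H)$.
\end{enumerate}
\end{lem}

\begin{proof}
The spectral sequence
\[
E_2^{p,q}=\bigoplus_k\Hom\bigl(H^k(E),H^{k+q}(F)[p]\bigr)\Longrightarrow\Hom(E,F[p+q])
\]
lives in the columns $p=0,1,2$, by Serre duality. The middle column therefore survives, which gives (1). If $E=F$ is spherical, the identity survives in column $0$, so $\ext^1(H,H)\leq1$ for $H=H(E)$. Also $\ext^1(H,H)=2\dim\Hom(H,H)-\chi(H,H)$ is even. This gives (2). For (3), see \cite[Lemma 2.7]{HMS}.
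\end{proof}

\subsection{Bundles on abelian surfaces}\label{ssec:abelian}

Let $(A,\Theta)$ be a principally polarised abelian surface, identified with its dual. Let $\F$ be the Fourier transform of $\Db(A)$, so that $\F(\cO_0)=\cO_A$. Classes of line bundles correspond to Rosati-symmetric endomorphisms, with $\Theta$ corresponding to $1$.

Let $t$ be a symmetric endomorphism such that $\Q(t)$ is a real quadratic field. Write $\gamma_1,\gamma_2$ for the two real images of $\gamma\in\Q(t)$, which are its eigenvalues on the tangent space. Put $\Nm\gamma=\gamma_1\gamma_2$, and let $\ind\gamma$ be the number of negative eigenvalues. A line bundle of nonzero class $\gamma\in\Z[t]$ has cohomology only in degree $\ind\gamma$, of dimension $|\Nm\gamma|$ \cite[\S 16]{Mum}.

\begin{dfn}
A vector bundle $V$ on $A$ \emph{has slope} $\gamma\in\Q(t)$ if, for some $n\geq1$ with $n^2\gamma\in\Z[t]$, its pullback $n^*V$ under multiplication by $n$ is a direct sum of line bundles of class $n^2\gamma$.
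\end{dfn}

Slopes add under tensor product. By the Krull--Schmidt theorem, a summand of a bundle of slope $\gamma$ has slope $\gamma$. The following is due to Mukai.

\begin{lem}\label{lem:slope}
Let $V$ have rank $r$ and slope $\gamma\neq0$. Then $H^\bullet(A,V)$ lies in degree $\ind\gamma$ and has dimension $r|\Nm\gamma|$. Moreover $\F V=\widehat V[-\ind\gamma]$, where $\widehat V$ is a bundle of rank $r|\Nm\gamma|$ and slope $-1/\gamma$.
\end{lem}

\begin{proof}
The bundle $V$ is a summand of $n_*n^*V$, and $\chi(n^*V)=n^4\chi(V)$. This gives the first claim. It applies equally to every twist of $V$ by $\mathrm{Pic}^0(A)$, so $\F V$ is a shifted bundle of the stated rank.

Let $M$ be a line bundle of class $\kappa=n^2\gamma$. By \cite[Proposition 3.11]{Muk}, $\kappa^*\widehat M$ is a sum of line bundles of class $-\kappa$. Write some positive integer as $m=\kappa\psi$ with $\psi\in\Z[t]$. Then $m^*\widehat M$ is a sum of line bundles of class $-\psi^2\kappa=-m^2/\kappa$, so $\widehat M$ has slope $-1/\kappa$. Finally, $\F V$ is a summand of $\F n_*n^*V\cong n^*\F(n^*V)$, so $\widehat V$ has slope $-n^2/\kappa=-1/\gamma$.
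\end{proof}

\subsection{Sums of units}

Let $K$ be a number field. Normalise its absolute values using the local degrees, so that the product formula holds, and put $\mathrm H(y)=\prod_v\max(1,|y|_v)$. Let $\Sigma$ be a finite set of places containing the archimedean ones. For $\Sigma$-integers, put
\[
\mathrm N_\Sigma(y)=\prod_{v\in\Sigma}|y|_v\leq\mathrm H(y),\qquad
\mathrm H_\Sigma(y_1,\dots,y_l)=\prod_{v\in\Sigma}\max_i|y_i|_v .
\]
A finite family is \emph{nondegenerate} if no nonempty subfamily sums to zero. We use the following consequence of the Subspace Theorem.

\begin{thm}[{\cite[Theorem 2]{Eve}, \cite[Proposition 6.2.1]{EG}}]\label{thm:evertse}
Given $l\geq1$, $\epsilon>0$ and $\Sigma'\subseteq\Sigma$, there is $c>0$ such that every nondegenerate family of $\Sigma$-integers $y_1,\dots,y_l$ satisfies
\[
\prod_{i=1}^l\mathrm N_\Sigma(y_i)\prod_{v\in\Sigma'}|y_1+\dots+y_l|_v\;\geq\;c\,\mathrm H_\Sigma(y_1,\dots,y_l)^{-\epsilon}\prod_{v\in\Sigma'}\max_i|y_i|_v .
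\]
\end{thm}

\begin{cor}\label{cor:units}
Given $l$, there is $c'$ such that every nondegenerate family of $\Sigma$-units $y_1,\dots,y_l$ with sum $z$ satisfies $\mathrm H(z/y_i)\leq c'\,\mathrm N_\Sigma(z)^2$ for all $i$.
\end{cor}

\begin{proof}
Taking $\Sigma'=\Sigma$ and $\epsilon=1/2$ gives $\mathrm N_\Sigma(z)\geq c\,\mathrm H_\Sigma(y_1,\dots,y_l)^{1/2}$. On the other hand,
\[
\mathrm H(z/y_i)=\prod_v\max(|z|_v,|y_i|_v)\leq l^{[K:\Q]}\,\mathrm H_\Sigma(y_1,\dots,y_l).\qedhere
\]
\end{proof}

\section{Walls and algebraic entropy}\label{sec:dynkin}

Throughout this section $\Gamma$ is an ADE graph, and $R$ is its set of roots modulo sign. We attach to each object a vector indexed by $R$ and follow this vector across walls.

\subsection{Multiplicities}

Let $\sigma=(Z,\cP)\in\Stab^\circ$. A stable object $E$ has $0<\chi(E,E)=2-\ext^1(E,E)$. Since $\chi$ is even, $E$ is spherical and its class is a root. Hence $\cP(\phi)$ is nonzero for only finitely many $\phi$ modulo $1$. Non-isomorphic stable objects $E,F$ of equal phase satisfy
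\begin{equation}\label{eq:obtuse}
\chi(E,F)=-\ext^1(E,F)\leq0,
\end{equation}
so their classes span a plane which $Z$ maps into a real line.

\begin{dfn}
A plane spanned by two roots is \emph{aligned} at $\sigma$ if $Z$ maps it into a real line. We call $\sigma$ \emph{regular} if no plane is aligned. For regular $\sigma$, the \emph{multiplicity vector} $x_\sigma(E)\in\Z_{\geq0}^R$ records in position $\alpha$ the number of stable factors of $E$ of class $\pm\alpha$, over all phases.
\end{dfn}

Suppose that $\alpha,\beta,\alpha+\beta$ are roots. The associated \emph{elementary map} of $\R_{\geq0}^R$ is
\begin{equation}\label{eq:elem}
(x_\alpha,\;x_{\alpha+\beta},\;x_\beta)\longmapsto(x_\alpha+x_{\alpha+\beta}-m,\;\;m,\;\;x_\beta+x_{\alpha+\beta}-m),\qquad m=\min(x_\alpha,x_\beta),
\end{equation}
with the other coordinates unchanged. On each side of the wall $x_\alpha=x_\beta$, it agrees with a matrix in $\mathrm{GL}_N(\Z)$. For a composite of elementary maps, the \emph{wall functions} are the differences $x_\alpha-x_\beta$ at the inputs of the successive factors, viewed as functions of the initial vector. They are continuous and positively homogeneous.

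\begin{ppn}\label{ppn:wall}
Let $\sigma,\sigma'\in\Stab^\circ$ be regular. There is a composite $f$ of finitely many elementary maps such that $x_{\sigma'}(E)=f(x_\sigma(E))$ for every spherical $E$. Each wall function $u$ of $f$ satisfies
\begin{equation}\label{eq:side}
u(x_\sigma(E))\,u(x_\sigma(F))\geq-\homb(E,F)
\end{equation}
for all spherical $E$ and $F$.
\end{ppn}

\begin{proof}
Each plane is aligned along a real hypersurface, and distinct planes give hypersurfaces meeting in codimension at least two. So we may join $\sigma$ to $\sigma'$ by a path which is regular except at finitely many points, where it crosses exactly one hypersurface transversally.

Let $\sigma_0=(Z_0,\cP_0)$ be a point of the path. Its phases form a discrete set. Hence, for nearby stability conditions, the Harder--Narasimhan filtration of any object is obtained by refining its $\sigma_0$-factors inside the categories $\cP_0(\phi)$. The classes of the simple objects of $\cP_0(\phi)$ lie in an open half of a line or plane. By \eqref{eq:obtuse} there are at most two such simples, and there can be two for at most one $\phi$ modulo $1$. If every $\cP_0(\phi)$ is semisimple, multiplicity vectors do not change at $\sigma_0$.

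Otherwise one $\cP_0(\phi)$ has simples $E_\alpha,E_\beta$, of classes $\alpha,\beta$, with $\ext^1(E_\alpha,E_\beta)=1$. Let $P$ and $Q$ be the two nonsplit extensions between them. Serre duality shows that the Yoneda product of the two extension classes is nonzero. The long exact sequences then show that $P$ and $Q$ have no $\Ext^1$ with either simple. So they are projective and injective in $\cP_0(\phi)$, and every object is a sum of copies of $E_\alpha,E_\beta,P,Q$.

For spherical $E$, let $M_E\in\cP_0(\phi)$ be the sum of its $\sigma_0$-factors with phases in $\phi+\Z$, each shifted to phase $\phi$. This is the torsion part of $H(E)$ for the torsion class $\cP_0(\phi)$ in the heart $\cP_0((\phi-1,\phi])$. By Lemma~\ref{lem:mukai} it is rigid, so
\[
M_E=E_\alpha^{\oplus a}\oplus E_\beta^{\oplus b}\oplus P^{\oplus p}\oplus Q^{\oplus q}\qquad\text{with } ab=0 .
\]
On one side of $\sigma_0$, the object $P$ is stable and $Q$ has factors $E_\alpha,E_\beta$. On the other side their roles are exchanged. The multiplicities in positions $\alpha,\alpha+\beta,\beta$ therefore change from $(a+q,p,b+q)$ to $(a+p,q,b+p)$. This is \eqref{eq:elem}, and the wall function takes the value $a-b$.

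Suppose that this value is positive for $E$ and negative for $F$. Then $\ext^1(M_E,M_F)\geq|u(x_\sigma(E))\,u(x_\sigma(F))|$. Apply Lemma~\ref{lem:mukai}(3) to $M_E\oplus M_F\subseteq H(E)\oplus H(F)$. As $H(E)$ and $H(F)$ are rigid, we obtain
\[
2\ext^1(M_E,M_F)\leq2\ext^1(H(E),H(F))\leq2\homb(E,F).
\]
This proves \eqref{eq:side}.
\end{proof}

\subsection{Algebraicity}

The right side of \eqref{eq:side} is unchanged when an autoequivalence is applied to both objects, whereas the multiplicities may grow exponentially. In the limit, a whole orbit therefore lies on one side of each wall.

\begin{thm}\label{thm:dynkin}
For every $g\in\Br_\Gamma$, the stretch factor of $g$ on $\D_\Gamma$ is an eigenvalue of a matrix in $\mathrm{GL}_N(\Z)$, where $N=|R|$.
\end{thm}

\begin{proof}
Choose a regular $\sigma$ with the standard heart, and write $x=x_\sigma$. Let $|\cdot|$ be the linear form on $\R^R$ which weights each coordinate by the height of the corresponding positive root. Then $|x(E)|$ is the length of $H(E)$ in the standard heart. Put
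\[
\ell_n=\sum_{i\in\Gamma}|x(g^nS_i)| .
\]
Length is subadditive in triangles, and each $E$ is an iterated extension of $|x(E)|$ shifted simples. Hence $\ell_{n+j}\leq\ell_n\ell_j$. For $G=\bigoplus_iS_i$, the same facts show that $\delta(G,g^nG)$ and $\ell_n$ have bounded ratio. Thus $\lambda:=\lambda(g)=\lim\ell_n^{1/n}$, and we may assume that $\lambda>1$.

The vector $x(gE)$ is a fixed permutation of $x_{g^{-1}\sigma}(E)$. By Proposition~\ref{ppn:wall}, $x(gE)=f(x(E))$ for all spherical $E$, where $f$ is a composite of elementary maps followed by this permutation. Choosing a side of each wall of $f$ gives a matrix in $\mathrm{GL}_N(\Z)$. Let $\mathcal B$ be the finite set of matrices obtained in this way.

Fix $1<\rho<\lambda$. Since $\ell_n\rho^{-n}\to\infty$, there are infinitely many $n$ such that $\ell_{n+j}\geq\rho^j\ell_n$ for all $j\geq0$. Pass to a sequence of such $n$ along which each $x(g^nS_i)/\ell_n$ converges, say to $y_i$. Since $f$ is continuous and homogeneous,
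\begin{equation}\label{eq:squeeze}
f^j(y_i)=\lim_n\frac{x(g^{n+j}S_i)}{\ell_n},\qquad\rho^j\leq\sum_i|f^j(y_i)|\leq\ell_j .
\end{equation}
The number $\homb(g^{n+j}S_i,g^{n+j'}S_{i'})$ does not depend on $n$. Dividing \eqref{eq:side} by $\ell_n^2$ and passing to the limit gives
\[
u(f^j(y_i))\,u(f^{j'}(y_{i'}))\geq0
\]
for every wall function $u$ and all $i,i',j,j'$. So all the vectors $f^j(y_i)$ lie weakly on the same side of each wall. Hence there is one $B\in\mathcal B$ with $f^j(y_i)=B^jy_i$ for all $i$ and $j$.

The series $\sum_j\sum_i|B^jy_i|\,z^j$ is a rational function whose poles are reciprocals of eigenvalues of $B$. Its coefficients are nonnegative, so by Pringsheim's theorem its radius of convergence is a pole. By \eqref{eq:squeeze}, the matrix $B$ has an eigenvalue in $[\rho,\lambda]$. As $\mathcal B$ is finite and $\rho<\lambda$ is arbitrary, $\lambda$ is an eigenvalue of some member of $\mathcal B$.
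\end{proof}

\begin{rmk}\label{rmk:open}
The proof uses that a path from $\sigma$ to $g^{-1}\sigma$ meets only finitely many walls. This fails for the affine and hyperbolic graphs of \cite{Lew}, and we do not know whether all their braids have algebraic stretch factors. The next section shows that the conclusion can fail in a K3 category with infinitely many roots.
\end{rmk}

\section{Constructing transcendental entropy}\label{sec:trans}

We first prove a formula for the stretch factor of $\tw_S\circ\Phi$, and then a transcendence criterion. Afterwards we verify the hypotheses of both on a Kummer surface.

\subsection{A renewal equation}

\begin{ppn}\label{ppn:renewal}
Let $X$ be a projective K3 surface, $S\in\Db(X)$ a spherical object and $\Phi$ an autoequivalence. Put $d_j=\homb(S,\Phi^jS)$. Suppose that the following hold.
\begin{enumerate}
\item There are integers $a_j$, for $j\geq1$, such that $\Hom^\bullet(S,\Phi^jS)$ lies in degree $a_j$ and $a_i+a_j\geq a_{i+j}+1$ for all $i,j\geq1$.
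\item There is $\mu\geq1$ such that $\homb(E,\Phi^jF)=O(\mu^j)$ for all $E,F$, and $\sum_{j\geq1}d_j\mu^{-j}=\infty$.
\end{enumerate}
Then $\lambda(\tw_S\circ\Phi)$ is the unique $\lambda>\mu$ such that $\sum_{j\geq1}d_j\lambda^{-j}=1$.
\end{ppn}

\begin{proof}
By (2), the series $D(z)=\sum_{j\geq1}d_jz^j$ increases from $0$ to $\infty$ on $[0,1/\mu)$, so $\lambda$ exists and is unique. Put $\Psi=\tw_S\circ\Phi$ and $S_j=\Phi^jS$. Then
\[
\Psi^n\cong\tw_{S_0}\tw_{S_1}\cdots\tw_{S_{n-1}}\Phi^n .
\]

\emph{Lower bound.} Choose a minimal $A_\infty$-model for the full subcategory of a dg enhancement on $S_{-1},\dots,S_n$, and compute with twisted complexes over it \cite[Chapter I]{Sei}. Consider a product $m_r$, with $r\geq2$, of morphisms along a chain $S_{i_0}\to\dots\to S_{i_r}$ with $i_0<\dots<i_r$. By (1), its degree is
\[
\sum_{p=1}^ra_{i_p-i_{p-1}}+2-r\;\geq\;a_{i_r-i_0}+1 .
\]
There are no morphisms $S_{i_0}\to S_{i_r}$ in that degree, so all such products vanish.

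Let $Y$ be a twisted complex on $\bigoplus_{k>i}W_k\otimes S_k$, where the $W_k$ are graded vector spaces and every component of the differential strictly increases $k$. The differential on the complex of morphisms from $S_i$ to $Y$ is a sum of products of the kind just considered. Therefore
\[
\Hom^\bullet(S_i,Y)=\bigoplus_{k>i}W_k\otimes\Hom^\bullet(S_i,S_k).
\]
By \eqref{eq:twist}, $\tw_{S_i}Y$ is a twisted complex of the same shape, with the new term $W_i=\Hom^\bullet(S_i,Y)[1]$. Starting from $Y=S_n$, we find that $\Psi^nS$ has this shape with $\dim W_k=b_{n-k}$, where
\[
b_0=1,\qquad b_m=\sum_{j=1}^md_jb_{m-j}.
\]
One more application gives $\homb(S_{-1},\Psi^nS)=b_{n+1}$. The series $\sum b_mz^m=1/(1-D(z))$ diverges at $z=1/\lambda$. Hence $\limsup b_m^{1/m}\geq\lambda$, and \eqref{eq:entropy} gives $\lambda(\Psi)\geq\lambda$.

\emph{Upper bound.} Let $G$ be a split generator. Fix $n$, and put
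\[
Y_i=\tw_{S_i}\cdots\tw_{S_{n-1}}\Phi^nG,\qquad Y_n=\Phi^nG,\qquad e_i=\homb(S_i,Y_{i+1}).
\]
For every $E$, repeated use of \eqref{eq:twist} gives
\begin{equation}\label{eq:upper}
\homb(E,Y_i)\leq\homb(E,\Phi^nG)+\sum_{k=i}^{n-1}e_k\homb(E,S_k).
\end{equation}
Apply this to $S_i$ and $Y_{i+1}$. By (2), there is a constant $C$, independent of $n$ and $i$, with
\[
e_i\leq C\lambda^{n-i}+\sum_{k>i}d_{k-i}e_k .
\]
Since $D(1/\lambda)=1$, downward induction yields $e_i\leq C(n-i)\lambda^{n-i}$. Now \eqref{eq:upper} with $E=G$ and $i=0$ gives $\homb(G,\Psi^nG)=O(n\lambda^n)$. Thus $\lambda(\Psi)\leq\lambda$.
\end{proof}

\subsection{Series with rotating signs}

\begin{ppn}\label{ppn:trans}
Let $\theta\in(0,1)$ be irrational, and put $\nu=e^{\pi\sqrt{-1}\,\theta}$ and $s_j=(-1)^{\lfloor j\theta\rfloor}$. Let $c_1,\dots,c_k$ and $\beta_1,\dots,\beta_k$ be nonzero algebraic numbers such that
\[
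|\beta_i|<1,\qquad\beta_i=\omega_i\,\nu^{n_i}\,|\beta_i|,
\]
where each $\omega_i$ is a root of unity and $n_i\in\{-1,0,1\}$. Suppose that $n_1=1$, and that $|\beta_i|<|\beta_1|$ whenever $i\neq1$ and $n_i=1$. Then
\[
\xi=\sum_{j\geq1}s_j\sum_{i=1}^kc_i\beta_i^{\,j}
\]
is transcendental.
\end{ppn}

\begin{proof}
Suppose that $\xi$ is algebraic. Choose a number field $K\subset\C$ and a set of places $\Sigma$ such that $\xi$ is a $\Sigma$-integer and $2$, the $c_i$ and the $\beta_i$ are $\Sigma$-units. As $\beta_1$ is not real, the inclusion $K\subset\C$ defines a place $v_0$ with $|\cdot|_{v_0}=|\cdot|^2$. Put $r=\max_i|\beta_i|$ and $r_1=|\beta_1|$.

\emph{Step 1: near periodicity.} Let $p/q$ be one of the infinitely many convergents of $\theta$ with $\eta:=q\theta-p>0$, and let $q'>q$ be the next denominator. Let $j_1<j_2<\cdots$ be the positive integers $j$ for which the fractional part of $j\theta$ lies in $[1-\eta,1)$. Put $\varepsilon=(-1)^p$. Then $s_{j+q}=-\varepsilon s_j$ if $j$ is one of the $j_m$, and $s_{j+q}=\varepsilon s_j$ otherwise. By construction,
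\begin{equation}\label{eq:close}
\|(j_m-j_{m'})\theta\|<\eta\qquad\text{for all }m,m'.
\end{equation}
The best approximation property of convergents then gives $j_{m+1}-j_m\geq q'$. By the three distance theorem, any $q+q'$ consecutive multiples of $\theta$ cut $\R/\Z$ into arcs of length at most $\eta$, so one of them lies in $[1-\eta,1)$. Therefore
\begin{equation}\label{eq:gaps}
(m-1)q'\leq j_m\leq2mq' .
\end{equation}

For each $i$, comparing the terms $j$ and $j+q$ gives
\[
(1-\varepsilon\beta_i^q)\sum_{j\geq1}s_j\beta_i^{\,j}=\sum_{j=1}^qs_j\beta_i^{\,j}-2\varepsilon\sum_{m\geq1}s_{j_m}\beta_i^{\,j_m+q}.
\]
Multiply by $c_i\prod_{l\neq i}(1-\varepsilon\beta_l^q)$, sum over $i$, and expand the products in the last term. This yields
\begin{equation}\label{eq:series}
z=\sum_{m\geq1}\;\sum_{i}\;\sum_{I\not\ni i}y_{m,i,I},\qquad y_{m,i,I}=\pm2c_i\,\beta_i^{\,j_m+q}\prod_{l\in I}\beta_l^{\,q},
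\end{equation}
where $I$ runs over subsets of $\{1,\dots,k\}$ and
\[
z=\xi\prod_l(1-\varepsilon\beta_l^q)-\sum_ic_i\prod_{l\neq i}(1-\varepsilon\beta_l^q)\sum_{j=1}^qs_j\beta_i^{\,j}.
\]
Each $y_{m,i,I}$ is a $\Sigma$-unit. The $\Sigma$-integer $z$ is a sum of $O(q)$ monomials in the $\beta_i$ of degree at most $kq$, with coefficients in a fixed finite set. So $\mathrm H(z)\leq e^{Cq}$ for a constant $C>0$ independent of $q$.

\emph{Step 2: a distinguished term.} Fix integers $m_0>k$ and then $M>m_0$ such that
\begin{equation}\label{eq:choice}
r_1^{-(m_0-1)}>e^{3C},\qquad r^{2M}e^{C+1}<r_1^{\,4m_0+2}.
\end{equation}
From now on $q\to\infty$, and implied constants may depend on $m_0$ and $M$. Put $y^*=y_{m_0,1,\varnothing}$. By \eqref{eq:gaps},
\begin{equation}\label{eq:size}
r_1^{(2m_0+1)q'}\ll|y^*|\ll r_1^{(m_0-1)q'} .
\end{equation}

Consider the family consisting of $-z$, omitted if zero, and all $y_{m,i,I}$ with $m\leq M$. Its size is bounded. By \eqref{eq:series} and \eqref{eq:gaps}, its sum is $O(r^{Mq'})$. Partition it into minimal subfamilies with zero sum and a nondegenerate remainder, possibly empty. We show that for large $q$ the term $y^*$ can belong to none of the parts.

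\emph{Step 3: $y^*$ is not in the remainder.} By \eqref{eq:gaps}, the remainder has $\mathrm H_\Sigma\leq e^{C'q'}$ for some $C'$ independent of $q$. If it contains $y^*$, then Theorem~\ref{thm:evertse} with $\Sigma'=\{v_0\}$ and $\epsilon=1/C'$ gives
\[
e^{Cq}\,r^{2Mq'}\gg e^{-q'}|y^*|^2\gg e^{-q'}r_1^{(4m_0+2)q'} .
\]
Since $q<q'$, this contradicts \eqref{eq:choice} for large $q$.

\emph{Step 4: $y^*$ is not in a vanishing part containing $-z$.} Otherwise $z$ is the sum of a nondegenerate family of $\Sigma$-units containing $y^*$. Corollary~\ref{cor:units} gives
\[
|y^*|^{-1}\leq\mathrm H(y^*)\leq\mathrm H(z)\,\mathrm H(z/y^*)\ll e^{3Cq}.
\]
This contradicts \eqref{eq:size} and \eqref{eq:choice} for large $q$.

\emph{Step 5: $y^*$ is not in any other vanishing part.} Otherwise $-y^*$ is the sum of a nondegenerate family of other terms. Let $y=y_{m,i,I}$ be one of them. By Corollary~\ref{cor:units}, $y/y^*$ has bounded height, so it lies in a finite subset of $K^\times$ that is independent of $q$. Up to a positive real factor and a factor from a fixed finite set, $y/y^*$ equals $\nu^e$, where
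\[
e=n_i(j_m+q)+bq-(j_{m_0}+q),\qquad b=\sum_{l\in I}n_l,\qquad|b|<k .
\]
Since $\nu$ is not a root of unity, $e$ is bounded.

If $n_i\leq0$, then $e\leq(k-1-m_0)q$, which is impossible for large $q$. So $n_i=1$ and $j_m-j_{m_0}=e-bq$. By \eqref{eq:close}, $\|e\theta\|\leq k\eta$. This tends to zero and $e$ is bounded, so $e=0$ for large $q$. Then \eqref{eq:close} reads $|b|\eta<\eta$, whence $b=0$ and $m=m_0$. It follows that
\[
|y/y^*|=|c_i/c_1|\;|\beta_i/\beta_1|^{\,j_{m_0}+q}\prod_{l\in I}|\beta_l|^q .
\]
As $n_i=1$ and $(i,I)\neq(1,\varnothing)$, this tends to zero. That is impossible in a finite subset of $K^\times$.

Steps 3--5 exclude every part of the partition, so $\xi$ is transcendental.
\end{proof}

\subsection{Preparation}

\begin{stp}\label{stp:kummer}
Let $(A,\Theta)$ be a principally polarised abelian surface with real multiplication. Choose a symmetric endomorphism $t$ generating a real quadratic field, with
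\[
t_1>2>|t_2| .
\]
A suitable unit in any quadratic order of symmetric endomorphisms will do. Define $\mu>1$ and $\theta\in(0,1)$ by
\[
t_1=\mu+\mu^{-1},\qquad t_2=\nu+\nu^{-1},\qquad\nu=e^{\pi\sqrt{-1}\,\theta}.
\]
Both $\mu$ and $\nu$ are algebraic. The number $\theta$ is irrational, since otherwise every conjugate of $t_2$ would lie in $[-2,2]$. Define $U_j\in\Z[t]$ by $U_0=0$, $U_1=1$ and $U_{j+1}=tU_j-U_{j-1}$. The two real images of $U_j$ are
\begin{equation}\label{eq:cheb}
\frac{\mu^j-\mu^{-j}}{\mu-\mu^{-1}}\qquad\text{and}\qquad\frac{\nu^j-\nu^{-j}}{\nu-\nu^{-1}}=\frac{\sin\pi j\theta}{\sin\pi\theta}.
\end{equation}
Thus, for $j\geq1$, the norm $\Nm U_j$ is nonzero with sign $s_j=(-1)^{\lfloor j\theta\rfloor}$.

Let $X$ be the Kummer surface of $A$. By \cite{BKR}, we may identify $\Db(X)$ with the derived category of sheaves on $A$ equivariant for $\iota=-1$. Then $\Hom^\bullet_X=(\Hom^\bullet_A)^\iota$. Choose a symmetric line bundle $L$ of class $t$, and put
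\[
\Phi=L\otimes\F(-).
\]
Both $L$ and the Poincar\'e bundle admit linearisations. Hence $\Phi$ lifts to an autoequivalence of $\Db(X)$ compatible with forgetting equivariance \cite{Plo}, and we denote the lift by $\Phi$ as well. Let $S=\cO_0$ with the trivial linearisation. Since $\iota$ acts on $\Ext^k_A(\cO_0,\cO_0)=\bigwedge^kT_0A$ by $(-1)^k$, the object $S$ is spherical in $\Db(X)$.
\end{stp}

\begin{lem}\label{lem:degree}
For $j\geq1$, the space $\Hom_A^\bullet(S,\Phi^jS)$ lies in degree $\lfloor j\theta\rfloor+2$ and has dimension $|\Nm U_j|$.
\end{lem}

\begin{proof}
We claim that $\Phi^jS=V_j[-\lfloor j\theta\rfloor]$, where $V_j$ is a bundle of rank $|\Nm U_j|$ and slope $U_{j+1}/U_j$. For $j=1$ we have $\Phi S=L$. Suppose that the claim holds for $j$. By \eqref{eq:cheb}, the first image of $U_{j+1}/U_j$ is positive. The second is negative exactly when $\lfloor(j+1)\theta\rfloor\neq\lfloor j\theta\rfloor$. So
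\[
\ind(U_{j+1}/U_j)=\lfloor(j+1)\theta\rfloor-\lfloor j\theta\rfloor .
\]
By Lemma~\ref{lem:slope}, $\Phi^{j+1}S$ is a bundle with the required shift, of rank $|\Nm U_{j+1}|$ and slope $t-U_j/U_{j+1}=U_{j+2}/U_{j+1}$. This proves the claim. Finally, $\Hom_A^\bullet(\cO_0,V_j)$ lies in degree $2$ and has dimension equal to the rank of $V_j$.
\end{proof}

\begin{lem}\label{lem:trace}
There is a periodic sequence of integers $\tau_j$ such that
\[
\homb_X(S,\Phi^jS)=\tfrac12s_j\,(\Nm U_j+\tau_j)\qquad\text{for all }j\geq1 .
\]
\end{lem}

\begin{proof}
For an equivariant complex $E$, let $f_E\in\Z^{16}$ record the supertraces of $\iota$ on the derived fibres of $E$ at the sixteen fixed points. The holomorphic Lefschetz formula gives
\[
2\chi_X(E,F)=\chi_A(E,F)+\tfrac14\langle f_E,f_F\rangle,
\]
where $\langle-,-\rangle$ is the standard inner product. The functor $\Phi$ preserves $\chi_X$ and $\chi_A$, so it preserves the last term too.

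The integer vectors $f_j=f_{\Phi^jS}$ therefore have constant norm, and two of them coincide, say $f_i=f_{i+p}$. The norm of $f_j-f_{j+p}$ does not depend on $j$, so $f_j$ is periodic. Put $\tau_j=\frac14\langle f_0,f_j\rangle$. By Lemma~\ref{lem:degree}, $\chi_A(S,\Phi^jS)=\Nm U_j$ and $\homb_X(S,\Phi^jS)=s_j\chi_X(S,\Phi^jS)$. The formula follows.
\end{proof}

\begin{lem}\label{lem:growth}
For all $E,F\in\Db(X)$, we have $\homb_X(E,\Phi^jF)=O(\mu^j)$.
\end{lem}

\begin{proof}
It suffices to prove the bound on $A$. It is preserved by shifts, cones and summands in each variable. Three consecutive powers of the very ample bundle $\Theta^{3}$ split generate $\Db(A)$ \cite[Theorem 4]{Orl}. So we may take $E=\Theta^{k'}$ and $F=\Theta^{k}$ with $k,k'>t_1$.

Put $W_0=1$, $W_1=k$ and $W_{j+1}=tW_j-W_{j-1}$. By induction, the first image of $W_{j+1}/W_j$ lies in $(1,t_1)$ for $j\geq1$. In particular, this ratio is neither $0$ nor $k'$. By Lemma~\ref{lem:slope}, $\Phi^jF$ is a shifted bundle of rank $|\Nm W_j|$ and slope $W_{j+1}/W_j$. The same lemma, applied to $E^{-1}\otimes\Phi^jF$, gives
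\[
\homb_A(E,\Phi^jF)=|\Nm(W_{j+1}-k'W_j)| .
\]
The first image of $W_j$ is $O(\mu^j)$ and the second is bounded, which proves the lemma.
\end{proof}

\subsection{Main result}

\begin{thm}\label{thm:main}
In Setup~\ref{stp:kummer}, let $\Psi=\tw_S\circ\Phi$. Then $\lambda(\Psi)$ is the unique $\lambda>\mu$ such that
\begin{equation}\label{eq:main}
\sum_{j\geq1}(-1)^{\lfloor j\theta\rfloor}\,\frac{\Nm U_j+\tau_j}{2}\,\lambda^{-j}=1,
\end{equation}
and this number is transcendental.
\end{thm}

\begin{proof}
We check the hypotheses of Proposition~\ref{ppn:renewal}. By Lemma~\ref{lem:degree}, we may take $a_j=\lfloor j\theta\rfloor+2$. Then
\[
a_i+a_j\geq\lfloor(i+j)\theta\rfloor+3=a_{i+j}+1,
\]
which is (1). The growth bound in (2) is Lemma~\ref{lem:growth}. By Lemma~\ref{lem:trace} and \eqref{eq:cheb}, we have $d_j\mu^{-j}=c\,|\sin\pi j\theta|+o(1)$ for some $c>0$. This does not tend to zero, so $\sum d_j\mu^{-j}$ diverges. Proposition~\ref{ppn:renewal} now gives \eqref{eq:main}.

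Suppose that $\lambda$ is algebraic. Expand $\Nm U_j$ using \eqref{eq:cheb}, and write the periodic sequence $\tau_j$ as a linear combination of powers of roots of unity. We obtain
\[
\tfrac12(\Nm U_j+\tau_j)\,\lambda^{-j}=\sum_{i=1}^kc_i\beta_i^{\,j}
\]
with nonzero algebraic coefficients $c_i$, where
\[
\beta_1=\frac{\mu\nu}{\lambda},\qquad\beta_2=\frac{\mu}{\nu\lambda},\qquad\beta_3=\frac{\nu}{\mu\lambda},\qquad\beta_4=\frac{1}{\mu\nu\lambda},
\]
and each remaining $\beta_i$ is a root of unity divided by $\lambda$. All the $\beta_i$ are algebraic. They have modulus less than one, since $\lambda>\mu$. In the notation of Proposition~\ref{ppn:trans}, only $\beta_1$ and $\beta_3$ have $n_i=1$, and $|\beta_3|<|\beta_1|$. That proposition says that the left side of \eqref{eq:main} is transcendental. But it equals $1$, a contradiction.
\end{proof}

\begin{exm}
Let $A$ be the square of an elliptic curve, with the product polarisation, and let $t=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Then $\mu\approx2.1537$ is the Salem number with minimal polynomial $x^4-3x^3+3x^2-3x+1$, and $\theta\approx0.4388$. The sequence $\Nm U_j$ begins
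\[
1,\quad1,\quad-5,\quad-9,\quad16,\quad55,\quad-29,\quad-279,\quad\dots
\]
It satisfies a linear recurrence, while its signs are not eventually periodic.
\end{exm}

\begin{cor}\label{cor:higher}
Let $X$ be as in Setup~\ref{stp:kummer}. For every smooth projective variety $Y$ and every $n\geq1$, the derived categories of $X\times Y$ and of the Hilbert scheme $X^{[n]}$ have autoequivalences with transcendental stretch factor.
\end{cor}

\begin{proof}
Let $G$ and $G_Y$ be split generators on $X$ and $Y$. Then $G\boxtimes G_Y$ split generates $\Db(X\times Y)$. The K\"unneth formula and \eqref{eq:entropy} give $\lambda(\Psi\boxtimes\mathrm{id})=\lambda(\Psi)$.

By \cite{BKR,Hai}, $\Db(X^{[n]})$ is the $\mathfrak S_n$-equivariant derived category of $X^n$, and $\Psi^{\boxtimes n}$ induces an autoequivalence $\Psi_n$ of it \cite{Plo}. The object $G_n$ induced from $G^{\boxtimes n}$ is a split generator. By adjunction,
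\[
\homb(G_n,\Psi_n^jG_n)=n!\,\homb(G,\Psi^jG)^n .
\]
Hence $\lambda(\Psi_n)=\lambda(\Psi)^n$, which is transcendental.
\end{proof}

\begin{thebibliography}{DHKK14}

\bibitem[ABM15]{ABM} R.~Anno, R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Stability conditions for Slodowy slices and real variations of stability}, Mosc. Math. J. \textbf{15} (2015).

\bibitem[BDL20]{BDL} A.~Bapat, A.~Deopurkar and A.~M. Licata, \emph{A Thurston compactification of the space of stability conditions}, arXiv:2011.07908.

\bibitem[BKT14]{BKT} P.~Baumann, J.~Kamnitzer and P.~Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem[BDJ20]{BDJ} J.~P. Bell, J.~Diller and M.~Jonsson, \emph{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020).

\bibitem[BDJK24]{BDJK} J.~P. Bell, J.~Diller, M.~Jonsson and H.~Krieger, \emph{Birational maps with transcendental dynamical degree}, Proc. Lond. Math. Soc. \textbf{128} (2024).

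\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. \textbf{166} (2007).

\bibitem[Bri09]{Bri09} T.~Bridgeland, \emph{Stability conditions and Kleinian singularities}, Int. Math. Res. Not. (2009).

\bibitem[BKR01]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[CZ02]{CZ} P.~Corvaja and U.~Zannier, \emph{Some new applications of the subspace theorem}, Compositio Math. \textbf{131} (2002).

\bibitem[DHKK14]{DHKK} G.~Dimitrov, F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Dynamical systems and categories}, Contemp. Math. \textbf{621} (2014).

\bibitem[Eve84]{Eve} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984).

\bibitem[EG15]{EG} J.-H. Evertse and K.~Gy\H{o}ry, \emph{Unit equations in Diophantine number theory}, Cambridge University Press, 2015.

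\bibitem[Fan18]{Fan} Y.-W. Fan, \emph{Entropy of an autoequivalence on Calabi--Yau manifolds}, Math. Res. Lett. \textbf{25} (2018).

\bibitem[FLP79]{Th2} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[Hai01]{Hai} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Hen22]{Hen} E.~Heng, \emph{Categorification and dynamics in generalised braid groups}, PhD thesis, Australian National University, 2022.

\bibitem[HMS08]{HMS} D.~Huybrechts, E.~Macr\`i and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. \textbf{144} (2008).

\bibitem[IU05]{IU} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

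\bibitem[KS02]{KS} M.~Khovanov and P.~Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Kik17]{Kik} K.~Kikuta, \emph{On entropy for autoequivalences of the derived category of curves}, Adv. Math. \textbf{308} (2017).

\bibitem[Lew24]{Lew} S.~Lewis, \emph{Real variations of stability on K3 categories}, arXiv:2407.07621.

\bibitem[LOW22]{LOW} F.~Luca, J.~Ouaknine and J.~Worrell, \emph{On the transcendence of a series related to Sturmian words}, preprint, 2022.

\bibitem[Lus90]{Lus} G.~Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Muk81]{Muk} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem[Mum70]{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

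\bibitem[Orl09]{Orl} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009).

\bibitem[Ouc20]{Ouc} G.~Ouchi, \emph{On entropy of spherical twists}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[Plo07]{Plo} D.~Ploog, \emph{Equivariant autoequivalences for finite group actions}, Adv. Math. \textbf{216} (2007).

\bibitem[Sei08]{Sei} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[ST01]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\bibitem[Thu88]{Thu} W.~P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988).

\bibitem[Yos20]{Yos} K.~Yoshioka, \emph{Categorical entropy for Fourier--Mukai transforms on generic abelian surfaces}, J. Algebra \textbf{556} (2020).

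\end{thebibliography}

\end{document}
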